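\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\calclayout

\begin{document}

\title{Stable rationality in families of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that stable rationality is not a constructible property in families of complex threefolds. We construct a one-parameter family of Gorenstein terminal Fano threefolds whose stably rational fibers form a countable set that is dense for the Euclidean topology. Resolving singularities gives a smooth projective family with the same property. Such families were known in dimension at least four, and they do not exist in dimension two. As a consequence, stably rational terminal Fano threefolds cannot be parametrized by finitely many families. The stably rational fibers come from the Noether--Lefschetz locus of an auxiliary family of K3 surfaces.
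\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a family $\mathcal X\to T$ of complex projective varieties, consider the set
\[
T_{\rm st}\coloneqq\{\text{closed } b\in T\mid \mathcal X_b\times\pp^m\text{ is rational for some }m\geq 0\}
\]
of points with stably rational fiber. If the family is smooth, then $T_{\rm st}$ is a countable union of closed subsets \cite{NS19,KT19}. For curves and surfaces the union is finite, by the classical rationality criteria. In dimension at least four it can be infinite: Hassett, Pirutka, and Tschinkel \cite{HPT18} found a family of fourfolds whose rational fibers are dense and whose very general fiber is not stably rational.

Ji and Moraga \cite{JM24} showed that some stronger properties behave better. Being toric is constructible, and so is being of cluster type in families of $\mathbb Q$-factorial terminal Fano varieties. Thus finitely many families parametrize the smooth cluster type Fano varieties of a given dimension. They also deduced from \cite{HPT18} that this fails for smooth rational Fano varieties of dimension $n\geq4$.

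This leaves dimension three, where the quadric surface bundles of \cite{HPT18} are not available. Hassett, Kresch, and Tschinkel \cite{HKT23} proved that stable rationality is not a deformation invariant of smooth threefolds, starting from the stably rational surfaces of \cite{BCSS85}. Recently, Tschinkel and Zhang \cite{TZ26} found stably rational smooth cubic threefolds, while the very general cubic threefold is not stably rational \cite{EGFS25}. In both cases, the stably rational fibers that are exhibited form finitely many algebraic families, so these results do not decide whether $T_{\rm st}$ is constructible. Voisin's work on the weaker property of universal $\mathrm{CH}_0$-triviality \cite{Voi17} suggests that it should not be (see \cite[Section 5]{TZ26}). Our main result confirms this.

\begin{theorem}\label{thm:main}
There exist a smooth connected curve $T$ and a family $\mathcal X\to T$ of Gorenstein terminal Fano threefolds over $\cc$ such that $T_{\rm st}$ is countable, and dense in $T$ for the Euclidean topology. There is also a smooth projective family of threefolds with this property. In particular, stable rationality is not constructible in families of threefolds.
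\end{theorem}

Following \cite{JM24}, we say that some families \defi{parametrize} a class of varieties if their closed fibers are, up to isomorphism, exactly the members of the class.

\begin{corollary}\label{cor:param}
No finite collection of projective morphisms of varieties parametrizes the stably rational Gorenstein terminal Fano threefolds over $\cc$.
\end{corollary}

The fibers in Theorem~\ref{thm:main} are birational to explicit conic bundles. For $\eps\in\cc^*$, the sum of quaternion classes
\begin{equation}\label{eq:alpha}
\alpha_\eps\coloneqq\bigl(x,(1-\eps t)(x-t)\bigr)+\bigl(x-1,t^2+1\bigr)\in\Br\cc(t,x)
\end{equation}
is the class of a conic. Let $X_\eps$ be a conic bundle over the $(t,x)$-plane with this generic fiber; an equation is given in~\eqref{eq:model}.

\begin{theorem}\label{thm:explicit}
The threefolds $X_\eps$ have the following properties.
\begin{enumerate}
\item The set of $\eps\in\cc^*$ for which $X_\eps\times\pp^5$ is rational is dense in $\cc$ for the Euclidean topology.
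\item If $X_\eps$ is stably rational, or merely retract rational, then $\eps^{-1}$ is integral over $\zz[1/2]$.
\end{enumerate}
\end{theorem}

By the recent proof of Shokurov's conjecture on conic bundles \cite{CKPZ26}, no fiber in Theorem~\ref{thm:main} is rational (Example~\ref{ex:irrational}). So our results do not decide whether rationality itself is constructible in dimension three.

The threefolds in \cite{BCSS85,HKT23,TZ26} are shown to be stably rational by fibering them in surfaces that are stably rational over $\cc(t)$. Our mechanism is different, and the generic fiber of $t\colon X_\eps\dashrightarrow\pp^1$ is not stably rational (Example~\ref{ex:generic}). We show that two conic bundles over $\pp^1_{\cc(t)}$ with four degenerate fibers are stably birational when a suitable map of odd degree relates them (Theorem~\ref{thm:comparison}). We use this to compare $X_\eps$ with a threefold that is rational because of another fibration. The maps of degree three that we need are given by rational points on a genus one curve over $\cc(t)$. This curve is the generic fiber of a K3 surface, so it has a rational point on a dense set of Noether--Lefschetz parameters.

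Several ingredients are adapted from earlier work. The comparison theorem uses the torsors of Colliot-Th\'el\`ene and Sansuc \cite{CS87}, written as intersections of two quadrics as in \cite{BCSS85,CSS87}. The density argument is Green's (see \cite[Proposition 5.20]{Voi03}), and it plays the same role in \cite{HPT18}. Theorem~\ref{thm:explicit}(2) uses a Brauer class of Artin--Mumford type \cite{AM72} and a variant of the specialization method \cite{Voi15,CP16} that, as in \cite{Sch19}, needs no explicit resolution.

\subsection{Outline}
Section~\ref{sec:preliminaries} collects facts about quadratic forms and conics. Section~\ref{sec:comparison} contains the comparison theorem. The two parts of Theorem~\ref{thm:explicit} are proved in Sections~\ref{sec:dense} and~\ref{sec:obstruction}. In Section~\ref{sec:proofs}, we construct the Fano models and deduce the main results. Section~\ref{sec:examples} gives some complements and open problems.

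\section{Preliminaries}\label{sec:preliminaries}

All fields have characteristic different from $2$ and contain a square root $i$ of $-1$. We write $K\coloneqq\cc(t)$. A \defi{family} is a flat projective morphism of varieties with connected fibers.

\subsection{Quadratic forms and Brauer groups}

We write $(a,b)\in\Br F$ for the class of a quaternion algebra over a field $F$. This symbol is symmetric and bimultiplicative, and depends only on square classes. It vanishes if $b$ is a nonzero value of $y^2-az^2$. Since $-1$ is a square, we have
\begin{equation}\label{eq:symbol}
(a,a)=0,\qquad (a,b)=(a+b,ab)\quad\text{if }a+b\neq0.
\end{equation}
At a discrete valuation $\ord$ for which $a$ is a unit, the residue of $(a,b)$ is the square class of $\bar a^{\ord b}$.

The forms of even dimension and square determinant make up the ideal $I^2F$ of the Witt ring. The \defi{Clifford invariant} is the homomorphism $I^2F\to\Br F$ that sends $r\langle1,-a\rangle\otimes\langle1,-b\rangle$ to $(a,b)$. We use the following classical theorems (see \cite{Lam05,GS06}).

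\begin{enumerate}[label=(F\arabic*)]
\item\label{f:tsen} (Tsen, Lang.) If $k$ is algebraically closed, then $\Br k(t)=0$, and every quadratic form of dimension at least $5$ over $k(t,x)$ is isotropic.
\item\label{f:albert} (Albert.) A six-dimensional form with square determinant is isotropic if and only if its Clifford invariant is a quaternion class. Together with~\ref{f:tsen}, this implies that a sum of quaternion classes over $k(t,x)$ is a quaternion class.
\item\label{f:springer} (Springer.) A form that becomes isotropic over an extension of odd degree is isotropic.
\item\label{f:witt} (Witt.) The conic $C_\alpha\colon ay^2+bz^2=w^2$ depends up to isomorphism only on $\alpha=(a,b)$. The kernel of $\Br F\to\Br F(C_\alpha)$ is $\{0,\alpha\}$.
\item\label{f:faddeev} (Faddeev.) In characteristic $0$, a class in $\Br F(\tau)$ with trivial residue at every closed point of $\aff^1_F$ comes from $\Br F$.
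\end{enumerate}

We also need a theorem of Amer \cite{Ame76}. We include a proof because the original is unpublished.

\begin{lemma}\label{lem:amer}
Let $f$ and $g$ be quadratic forms on a finite-dimensional $F$-vector space $E$. If $q\coloneqq f+\tau g$ vanishes on an $m$-dimensional subspace of $E\otimes F(\tau)$, then $f$ and $g$ both vanish on an $m$-dimensional subspace of $E$.
\end{lemma}

\begin{proof}
We use the same letters for the bilinear forms, so that $f(u,u)=f(u)$. Choose linearly independent $v_1,\dots,v_m\in E[\tau]$ that span a totally isotropic subspace, with the sum of the degrees $d_j\coloneqq\deg v_j$ minimal. Let $u_j$ be the leading coefficient of $v_j$.

Consider a nontrivial combination $u=\sum c_ju_j$. Let $d=d_k$ be maximal among the $d_j$ with $c_j\ne0$, and put
\[
v\coloneqq\sum c_j\tau^{d-d_j}v_j=\tau^du+\tau^{d-1}u'+\cdots.
\]
We may replace $v_k$ by $v$ without changing the span, so $u\neq0$ by minimality. Thus the $u_j$ are independent. The top coefficients of the equations $q(v_j,v_l)=0$ show that $g$ vanishes on their span.

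It remains to show that $f(u)=0$. Suppose not. Then $q(u)=f(u)\in F^*$, so the reflection $\sigma(w)\coloneqq w-2q(w,u)u/f(u)$ is an isometry that preserves $E[\tau]$. Since $g(u_j,u)=0$, we have $\deg\sigma(v_j)\leq d_j$. The coefficient of $\tau^{2d}$ in $q(v)=0$ gives $f(u)+2g(u,u')=0$. Hence the coefficient of $\tau^d$ in $q(v,u)$ is $f(u)/2$, and $\deg\sigma(v)<d$. This contradicts minimality.
\end{proof}

\subsection{Conic bundles and retract rationality}

\begin{definition}
Let $\alpha\in\Br K(x)$ be a sum of quaternion classes. By~\ref{f:albert} and~\ref{f:witt}, it defines a conic $C_\alpha$ over $K(x)=\cc(t,x)$. We write $X(\alpha)$ for any complex threefold with function field $K(x)(C_\alpha)$.
\end{definition}

For $\eps,c\in\cc^*$, we set
\begin{equation}\label{eq:alpha-c}
\begin{aligned}
\alpha_{\eps,c}&\coloneqq\bigl(x,(1-\eps t)(x-ct)\bigr)+\bigl(x-1,t^2+1\bigr)\\
&\phantom{:}=\bigl(t(1-\eps t),x\bigr)+\bigl(t^2+1,x-1\bigr)+\bigl(t,x-ct\bigr).
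\end{aligned}
\end{equation}
The two expressions agree because $(x,ct-x)=(ct,x(ct-x))$ by~\eqref{eq:symbol}. In this notation, $X_\eps=X(\alpha_{\eps,1})$.

\begin{definition}
A variety $X$ is \defi{retract rational} if there are dense open subsets $W\subset X$ and $W'\subset\aff^n$, and morphisms $W\to W'\to W$ whose composition is the identity.
\end{definition}

This property is birationally invariant, and stably rational complex varieties have it.

\section{Stably birational conic bundles}\label{sec:comparison}

In this section, we give a criterion for moving the degenerate fibers of a conic bundle over $\pp^1_K$ without changing its stable birational type. Fix $a_1,a_2,a_3\in K^*$. Put $a_4\coloneqq a_1a_2a_3$ and $N_j\coloneqq y_j^2-a_jz_j^2$ for $1\leq j\leq4$.

\begin{theorem}\label{thm:comparison}
Let $e=(e_1,e_2,e_3)$ and $e'=(e_1',e_2',e_3')$ each consist of three distinct elements of $K$, and let
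\[
\alpha\coloneqq\sum_{j=1}^3(a_j,x-e_j)\in\Br K(x),\qquad
\alpha'\coloneqq\sum_{j=1}^3(a_j,s-e_j')\in\Br K(s).
\]
Assume that there are a rational function $\varphi\in K(x)$ of odd degree, and nonzero values $n_1,\dots,n_4$ of the forms $N_1,\dots,N_4$ over $K(x)$, such that
\begin{equation}\label{eq:hyp}
(\varphi-e_j')\,n_4=(x-e_j)\,n_j\qquad\text{for }j=1,2,3.
\end{equation}
Then $X(\alpha)\times\pp^5$ and $X(\alpha')\times\pp^5$ are birational.
\end{theorem}

The idea is to find one variety that is fibered over both $X(\alpha)$ and $X(\alpha')$ in intersections of two quadrics. For a field $F\supset K$ and $c=(c_1,c_2,c_3)\in(F^*)^3$, define $Y(c,e)\subset\pp^7_F$ by
\[
c_1N_1+e_1N_4=c_2N_2+e_2N_4=c_3N_3+e_3N_4.
\]
The last part of the next lemma is related to the rationality of universal torsors over Ch\^atelet surfaces \cite{CSS87} and quartic del Pezzo surfaces \cite{TZ26}. It has a short direct proof because the $a_j$ and $e_j$ lie in $\cc(t)$.

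\begin{lemma}\label{lem:quadrics}
The variety $Y=Y(c,e)$ has the following properties.
\begin{enumerate}
\item It is geometrically integral of dimension $5$.
\item If it has a point over an extension of $F$ of odd degree, then $Y(F)\neq\emptyset$.
\item If $Y(F)\neq\emptyset$ and $\sum_{j=1}^3(a_j,c_j)=0$ in $\Br F$, then $Y$ is $F$-rational.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_4\coloneqq1$. The pencil of quadrics defining $Y$ consists of the forms
\[
q_r=\sum_{j=1}^4r_jc_jN_j,\qquad r_1+r_2+r_3=0,\qquad r_4=r_1e_1+r_2e_2+r_3e_3.
\]
Since the $e_j$ are distinct, at most one $r_j$ vanishes when $r\neq0$. So the singular locus of a member of the pencil is either empty or one of the four lines with coordinates $(y_j:z_j)$. None of these lines lies in $Y$. By the Jacobian criterion, $Y$ is a complete intersection with finitely many singular points. It is therefore geometrically normal and connected, which proves~(1).

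Part~(2) follows from~\ref{f:springer}, applied to the generic member of the pencil, and Lemma~\ref{lem:amer} with $m=1$.

For~(3), we first show that $Y$ contains a line defined over $F$. Take $(r_1,r_2,r_3)=(1,\tau,-1-\tau)$. We compare the form $q\coloneqq q_r$ over $F(\tau)$ with $q_0\coloneqq\sum r_jN_j$. Both have dimension $8$ and square determinant. In the Witt ring of $F(\tau)$,
\[
q_0-q=\sum_{j=1}^3r_j\langle1,-a_j\rangle\otimes\langle1,-c_j\rangle,
\]
so $q$ and $q_0$ have the same Clifford invariant. The form $q_0$ is defined over $\cc(t,\tau)$. By~\ref{f:tsen}, it is Witt equivalent to a four-dimensional form with square determinant. Hence its Clifford invariant is a quaternion class.

Since $Y(F)\ne\emptyset$, the form $q$ is the sum of a hyperbolic plane and a six-dimensional form with square determinant. The latter is isotropic by~\ref{f:albert}. Thus $q$ vanishes on a two-dimensional subspace, and Lemma~\ref{lem:amer} gives an $F$-line $\ell\subset Y$.

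Choose coordinates $u_0,u_1,w_0,\dots,w_5$ with $\ell=\{w_0=\dots=w_5=0\}$. The equations of $Y$ become
\[
u_0A_0(w)+u_1A_1(w)+A_2(w)=u_0B_0(w)+u_1B_1(w)+B_2(w)=0,
\]
with $A_0,A_1,B_0,B_1$ linear. Suppose that $A_0B_1=A_1B_0$. By unique factorization, either the rows or the columns of $\left(\begin{smallmatrix}A_0&A_1\\B_0&B_1\end{smallmatrix}\right)$ are linearly dependent over $F$. In the first case, some member of the pencil is singular along $\ell$. In the second, all members are singular at a point of $\ell$. Both contradict the first paragraph. So we can solve for $u_0$ and $u_1$, and projection from $\ell$ is a birational map $Y\dashrightarrow\pp^5_F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
The open set $G\coloneqq\{N_1N_2N_3N_4\neq0\}\subset\pp^7_K$ is a torus. Indeed, it is the group of units of $\prod_jK[\theta]/(\theta^2-a_j)$ modulo scalars. The map
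\[
\chi\coloneqq(N_1/N_4,\ N_2/N_4,\ N_3/N_4)\colon G\to\mathbb G_m^3
\]
is a surjective homomorphism with connected kernel, as one sees by factoring the $N_j$ over $\overline K$. Let $Z$ be the variety of triples $(x,s,g)$ with $x\neq e_j$, $s\neq e_j'$, $g\in G$, and
\begin{equation}\label{eq:Z}
\chi_j(g)=\frac{s-e_j'}{x-e_j}\qquad\text{for }j=1,2,3.
\end{equation}
It is a torsor under $\ker\chi$ over an open subset of $\aff^2_K$, so it is integral. Let $\Omega\coloneqq K(Z)$.

Eliminating $s$ identifies the generic fiber of $x\colon Z\to\aff^1$ with a dense open subset of $Y\coloneqq Y((x-e_j)_j,e')$ over $K(x)$. Replacing $g$ by $g^{-1}$ and eliminating $x$ identifies the generic fiber of $s\colon Z\to\aff^1$ with a dense open subset of $Y'\coloneqq Y((s-e_j')_j,e)$ over $K(s)$.

The equations~\eqref{eq:hyp} give a $K(x)$-point of $Z$ of the form $(x,\varphi(x),g(x))$. This is a rational point of $Y$. It is also a point of $Y'$ over an extension of $K(s)$ of degree $\deg\varphi$. So $Y'$ has a rational point by Lemma~\ref{lem:quadrics}(2).

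Let $F\coloneqq K(x)(C_\alpha)$ and $F'\coloneqq K(s)(C_{\alpha'})$ be the function fields of $X(\alpha)$ and $X(\alpha')$. Since $\alpha_F=0$, Lemma~\ref{lem:quadrics}(3) shows that $\Omega(C_\alpha)=F(Y)$ is purely transcendental of degree $5$ over $F$. In the same way, $\Omega(C_{\alpha'})=F'(Y')$ is purely transcendental of degree $5$ over $F'$.

Finally, choose homogeneous coordinates for $g$ in $\Omega$. Then~\eqref{eq:Z} gives
\[
\alpha+\alpha'=\sum_{j=1}^3(a_j,N_jN_4)=\sum_{j=1}^4(a_j,N_j)=0\quad\text{in }\Br\Omega.
\]
By~\ref{f:witt}, the two conics are isomorphic over $\Omega$, so $\Omega(C_\alpha)\cong\Omega(C_{\alpha'})$.
\end{proof}

\section{Stably rational conic bundles in families}\label{sec:dense}

The goal of this section is the first half of Theorem~\ref{thm:explicit}.

\begin{theorem}\label{thm:dense}
The set of $\eps\in\cc^*$ for which $X_\eps\times\pp^5$ is rational is dense in $\cc$ for the Euclidean topology.
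\end{theorem}

We will compare $X_\eps=X(\alpha_{\eps,1})$ with $X(\alpha_{\eps,\eps})$. For the second threefold, the lines $x=1$, $\eps t=1$, and $x=\eps t$ of the ramification divisor pass through one point, and this makes it rational.

\begin{lemma}\label{lem:rational}
If $\eps\notin\{0,\pm i\}$, then $X(\alpha_{\eps,\eps})$ is rational.
\end{lemma}

\begin{proof}
Put $v\coloneqq(x-\eps t)/(1-\eps t)$. Then $\eps t=(x-v)/(1-v)$, so $\cc(t,x)=\cc(v,x)$. Let $L_\pm\coloneqq(x-v)\pm i\eps(1-v)$. We have
\[
t^2+1=\frac{L_+L_-}{\eps^2(1-v)^2},\qquad
x-1=\frac{\eps+i}{2\eps}L_++\frac{\eps-i}{2\eps}L_-.
\]
By~\eqref{eq:symbol}, it follows that $\alpha_{\eps,\eps}=(x,v)+(L_+,L_-)$.

Now put $m\coloneqq L_+/x$. Then
\[
v=\frac{(1-m)x+i\eps}{1+i\eps},\qquad L_-=(2-m)x-2v.
\]
So $\cc(t,x)=\cc(m)(x)$, and $v$ and $L_-$ are linear polynomials in $x$ with constant terms in $\cc^*$. The class $\alpha_{\eps,\eps}=(x,vL_-)+(m,L_-)$ therefore has trivial residue at $x=0$. On the $x$-line over $\cc(m)$, it can ramify only at the zeros of $v$ and $L_-$ and at infinity.

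Choose a coordinate $w$ on this line for which these points lie in $\{0,1,\infty\}$. By~\ref{f:faddeev} and~\ref{f:tsen}, there are $a,b\in\cc(m)^*$ with
\[
\alpha_{\eps,\eps}=(a,w)+(b,w-1)=\bigl(a(w-1),bw\bigr).
\]
The equation $a(w-1)y^2+bwz^2=1$ of the conic can be solved for $w$. Hence the function field of $X(\alpha_{\eps,\eps})$ is $\cc(m,y,z)$.
\end{proof}

From now on, write $\eps=\nu^2$ with $\eps\notin\{0,1,\pm i\}$. Define the following linear polynomials in $t$:
\[
\kappa\coloneqq\frac{\nu t-1}{\nu-1},\qquad
M\coloneqq2\nu\kappa-\nu+1=\frac{2\nu^2t-\nu^2-1}{\nu-1}.
\]
Define also two quadratic polynomials in a variable $B$:
\[
\Gamma(B)\coloneqq tB^2+2\kappa B+1,\qquad D(B)\coloneqq4B^2+4MB+(\nu+1)^2.
\]
Up to constant factors, their discriminants are
\begin{equation}\label{eq:disc}
\kappa^2-t=\frac{(t-1)(\nu^2t-1)}{(\nu-1)^2},\qquad M^2-(\nu+1)^2=4\nu^2(\kappa^2-t).
\end{equation}

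\begin{proposition}\label{prop:cubic-map}
Assume that there are $A,B,y\in K$ with
\begin{equation}\label{eq:curve}
A^2=\Gamma(B),\qquad(t^2+1)\,y^2=D(B).
\end{equation}
Then $X_\eps\times\pp^5$ is rational.
\end{proposition}

\begin{proof}
Put
\[
\gamma\coloneqq\frac{2B+1}{\nu},\qquad
\delta\coloneqq-\frac{1+2\kappa B}{\nu}=\frac{tB^2-A^2}{\nu},
\]
and let $U\coloneqq x+\gamma+\delta-1$ and $V\coloneqq\gamma x+\delta$. If $\delta$ were zero, we would have $B\neq0$ and $t=(A/B)^2$. So $\delta\neq0$. It follows that
\[
\varphi\coloneqq xU^2/V^2
\]
has a zero of odd order at $x=0$ and a pole at infinity. Its other zeros have even order, so $\deg\varphi$ is odd.

Since $1-\kappa=\nu(t-\kappa)$, we have $\gamma+\delta-1=2tB+tB^2-A^2$. Let $\xi^2=x$, $\theta^2=t$, and $g\coloneqq1-\gamma$. Comparing coefficients of powers of $\xi$ gives
\begin{align*}
\xi U-V&=(\xi-1)(\xi^2+g\xi+\delta),\\
\xi U-\nu\theta V&=(\xi-\theta)(\xi-B\theta-A)(\xi-B\theta+A).
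\end{align*}
Multiplying each identity by its image under $\xi\mapsto-\xi$, we get
\begin{align*}
xU^2-V^2&=(x-1)\,n_2,& n_2&\coloneqq\bigl(x+\delta-\tfrac12g^2\bigr)^2-\tfrac14g^2(g^2-4\delta),\\
xU^2-\eps tV^2&=(x-t)\,n_3,& n_3&\coloneqq(x-A^2-tB^2)^2-t(2AB)^2.
\end{align*}
Moreover,
\[
\nu^2(g^2-4\delta)=(\nu-1-2B)^2+4\nu(1+2\kappa B)=D(B)=(t^2+1)\,y^2.
\]

Now take $(a_1,a_2,a_3)=(t(1-\eps t),\,t^2+1,\,t)$, $e=(0,1,t)$, and $e'=(0,1,\eps t)$. Put $n_1\coloneqq U^2$ and $n_4\coloneqq V^2$. Each $n_j$ is a nonzero value of $N_j$, and~\eqref{eq:hyp} holds. By~\eqref{eq:alpha-c} and Theorem~\ref{thm:comparison}, the variety $X_\eps\times\pp^5$ is birational to $X(\alpha_{\eps,\eps})\times\pp^5$. The latter is rational by Lemma~\ref{lem:rational}.
\end{proof}

The first equation in~\eqref{eq:curve} is a conic with a rational point. Writing $P\coloneqq w^2-t$ and $L\coloneqq\kappa-w$, it is parametrized by $B=2L/P$ and $A=1+wB$. Then $P^2D(B)$ is the polynomial
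\[
R_\nu(t,w)\coloneqq16L^2+8MLP+(\nu+1)^2P^2,
\]
which has total degree $4$ in $(t,w)$. Let $E_\nu$ be the smooth projective curve over $K$ with affine equation
\begin{equation}\label{eq:double-plane}
z^2=(t^2+1)\,R_\nu(t,w).
\end{equation}
Since $t$ and $t^2+1$ are not squares in $K$, a $K$-point of $E_\nu$ has $w\neq\infty$ and $P\neq0$. Thus every $K$-point of $E_\nu$ gives a solution of~\eqref{eq:curve}.

\begin{lemma}\label{lem:K3}
There are a nonempty Zariski open set $S\subset\cc$ and a smooth projective family of K3 surfaces $\Sigma\to S$, with a morphism $t\colon\Sigma\to\pp^1$, such that the following hold for every $\nu\in S$:
\begin{enumerate}
\item the generic fiber of $\Sigma_\nu\to\pp^1$ is $E_\nu$, and it has genus one, and
\item the fibers of $\Sigma_\nu\to\pp^1$ over $1$, $\nu^{-2}$, $i$, and $-i$ are singular.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $R_\nu(\pm i,w)$ has four distinct roots for all but finitely many $\nu$. Specialize $t$ to $\pm i$. By~\eqref{eq:disc}, we have $\kappa^2\neq t$, and $D$ has two distinct roots $B_1,B_2$. They are nonzero because $\nu\ne-1$. The resultant of $\Gamma$ and $D$ is a rational function of $\nu$. It does not vanish at $\nu=0$, where $D=(2B+1)^2$ and $\Gamma(-1/2)=t/4$. So $\Gamma(B_j)\neq0$ for general $\nu$. Now
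\[
R_\nu=4(B_1P-2L)(B_2P-2L),
\]
and $B_jP-2L$ is a quadratic polynomial in $w$ with discriminant $4\Gamma(B_j)$. A common root of the two factors would satisfy $P=L=0$, and hence $\kappa^2=t$. This proves the claim. In particular, $E_\nu$ has genus one.

Next, we view~\eqref{eq:double-plane} as a double cover of $\pp^2$. Its branch curve is the sextic formed by the lines $t=\pm i$ and the quartic $R_\nu=0$. The two lines meet at a point $O$ at infinity, which is not on the quartic because the coefficient of $w^4$ in $R_\nu$ is nonzero. By the claim, each line meets the quartic transversally, so the quartic is reduced. The part of degree $4$ of $R_\nu$ is
\[
w^2\Bigl((\nu+1)^2w^2+\frac{16\nu^2t}{\nu-1}\Bigl(\frac{\nu t}{\nu-1}-w\Bigr)\Bigr).
\]
It has a root of multiplicity exactly two, so the quartic is not a union of four concurrent lines. Every other reduced plane quartic has only simple singularities. Hence the sextic has only simple singularities, and the minimal resolution $\Sigma_\nu$ of the double plane is a K3 surface. The pencil of lines through the node $O$ defines the morphism $t\colon\Sigma_\nu\to\pp^1$. Performing the resolution over $\cc(\nu)$ and spreading out gives $\Sigma\to S$, and proves~(1).

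The fibers over $\pm i$ contain the lines $t=\pm i$. At $t=1$ and $t=\nu^{-2}$, we have $\kappa^2=t$ by~\eqref{eq:disc}, so $w=\kappa$ is a multiple root of $R_\nu$. Thus each of the four fibers contains a rational curve, which proves~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By Proposition~\ref{prop:cubic-map}, it suffices to show that every disc $S_0\subset S$ contains a point $\nu$ with $E_\nu(K)\neq\emptyset$. Over $S_0$, identify the lattices $H^2(\Sigma_\nu,\zz)$ with a fixed lattice $\Lambda$. Let $f\in\Lambda$ be the class of a fiber of $t$, and let $\omega(\nu)\in\Lambda_\cc$ be a generator of $H^{2,0}(\Sigma_\nu)$ that depends holomorphically on $\nu$.

We claim that the line $\cc\,\omega(\nu)$ is not constant. Otherwise, all the $\Sigma_\nu$ with $\nu\in S_0$ would be isomorphic, by the Torelli theorem \cite[Chapter 7]{Huy16}. A K3 surface has countably many genus one fibrations up to automorphisms of $\pp^1$, and each has finitely many singular fibers. By Lemma~\ref{lem:K3}(2), the cross-ratio of $1,i,-i,\nu^{-2}$ would take only countably many values on $S_0$. This is false.

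So there is $\nu_0\in S_0$ where the derivative $\omega'$ is not proportional to $\omega$. Differentiating $\omega\cdot\omega=0$ gives $\omega\cdot\omega'=0$. Since $\omega\cdot\overline\omega\neq0$, it follows that $\omega'(\nu_0)$ does not lie in the span of $\omega(\nu_0)$ and $\overline{\omega(\nu_0)}$. Hence there is $\eta\in\Lambda_{\mathbb R}$ with
\[
\omega(\nu_0)\cdot\eta=0,\qquad\omega'(\nu_0)\cdot\eta\neq0.
\]
By Rouch\'e's theorem, the function $\nu\mapsto\omega(\nu)\cdot\eta'$ has a zero in $S_0$ for every $\eta'\in\Lambda_{\mathbb R}$ close to $\eta$.

The fiber class of a genus one fibration on a K3 surface is primitive \cite[Chapter 2]{Huy16}, and $\Lambda$ is unimodular. So there is $\lambda_0\in\Lambda$ with $\lambda_0\cdot f=1$. We may take $\eta'=\lambda/n$, with $\lambda\in\lambda_0+2\Lambda$ and $n$ a large integer. Then $\lambda$ has type $(1,1)$ on $\Sigma_\nu$ for some $\nu\in S_0$. By the Lefschetz theorem on $(1,1)$-classes, $E_\nu$ has a divisor of odd degree $\lambda\cdot f$. It also has a divisor of degree $2$, and hence one of degree $1$. Since $E_\nu$ has genus one, Riemann--Roch gives a $K$-point.
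\end{proof}

\section{An obstruction to retract rationality}\label{sec:obstruction}

We now prove the second half of Theorem~\ref{thm:explicit}.

\begin{theorem}\label{thm:obstruction}
If $\eps^{-1}$ is not integral over $\zz[1/2]$, then $X_\eps$ is not retract rational.
\end{theorem}

The integral closure of $\zz[1/2]$ in $\cc$ is the intersection of the valuation rings that contain it. So we can fix a valuation $\mathrm v$ on $\cc$ with $\mathrm v(2)=0$ and $\mathrm v(\eps)>0$. Its residue field $k$ is algebraically closed of characteristic different from $2$.

The two summands of $\alpha_\eps$ in~\eqref{eq:alpha} become equal on $X_\eps$. The next lemma says that this common class has no residues along curves defined over a henselian extension of $(\cc,\mathrm v)$.

\begin{lemma}\label{lem:local}
Let $(F,\mathrm v)$ be a henselian valued field extending $(\cc,\mathrm v)$. Let $t,x\in F(\!(\pi)\!)$ be such that $x$, $x-1$, $x-t$, $1-\eps t$, and $t^2+1$ are nonzero. Assume that
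\[
\beta\coloneqq(x-1,t^2+1)=\bigl(x,(1-\eps t)(x-t)\bigr)\quad\text{in }\Br F(\!(\pi)\!).
\]
Then $\beta$ has trivial residue in $F^*/F^{*2}$.
\end{lemma}

\begin{proof}
Write $\ord$ for the $\pi$-adic valuation, and use bars for reduction modulo $\pi$. A unit of $F[\![\pi]\!]$ is a square if its reduction is.

Suppose first that $\ord x\geq0$. If $\bar x=1$, then $x$ is a square and $\beta=0$. So assume that $x-1$ is a unit. The first expression for $\beta$ shows that the residue is trivial unless $\ord(t^2+1)$ is odd. In that case $\ord t=0$, $\bar t=\pm i$, and the residue is $\bar x-1$. If $\bar x\in\{0,\bar t\}$, this lies in $\cc^*$ and is a square. Otherwise, $x$ and $x-t$ are units. So is $1-\eps t$, because $\mathrm v(\eps)>0$. The second expression then shows that the residue is trivial.

Suppose next that $\ord x<0$. Then $(x-1)/x$ is a square, so $\beta=(x,t^2+1)$. If $\ord t<0$, then $t^2+1$ is a square and $\beta=0$. If $\ord t\geq0$, then $(x-t)/x$ is a square, so
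\[
\beta=(x,t^2+1)=(x,1-\eps t).
\]
Here we use that $F$ is henselian. If $\mathrm v(\bar t)\geq0$, then $1-\eps\bar t$ is a nonzero square in $F$. If $\mathrm v(\bar t)<0$, then $\bar t^{\,2}+1$ is a nonzero square in $F$. In both cases $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Assume that there are morphisms $W\to W'\to W$ with composition the identity, where $W\subset X_\eps$ and $W'\subset\aff^n$ are dense and open. We may shrink $W$ and replace $W'$ by its preimage. So we may assume that $t$ and $x$ are regular on $W$, that the five functions in Lemma~\ref{lem:local} are invertible on $W$, and that $\alpha_\eps$ vanishes in $\Br W$. We may also assume that the generic fiber of $(t,x)\colon W\to\aff^2$ is open in $C_{\alpha_\eps}$. Let $\beta\coloneqq(x-1,t^2+1)\in\Br W$.

We first find a point at which $\beta$ is nonzero. The Gauss extension of $\mathrm v$ to $\cc(t,x)$ has residue field $k(t,x)$. The entries of $\alpha_\eps$ and $\beta$ are units for this valuation, and the reductions of these classes are
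\[
\alpha_0=(x,x-t)+\beta_0,\qquad\beta_0=(x-1,t^2+1).
\]
The class $\beta_0$ has residue $t^2+1$ along $x=1$, and $\alpha_0-\beta_0$ has residue $t$ along $x=0$. Thus $\beta_0\notin\{0,\alpha_0\}$. By~\ref{f:albert} and~\ref{f:witt}, the field $k'\coloneqq k(t,x)(C_{\alpha_0})$ splits $\alpha_0$ but not $\beta_0$.

Choose a henselian valued extension $F$ of $\cc(t,x)$ with residue field $k'$. An Azumaya algebra over a henselian local ring splits if its reduction does, so $\alpha_\eps$ vanishes over $F$. On the other hand, $\beta$ does not vanish over $F$, since an $F$-point of its conic would reduce to a $k'$-point. As $C_{\alpha_\eps}$ becomes isomorphic to $\pp^1_F$, there is a point $p_1\in W(F)$ over the generic point $(t,x)$ of $\aff^2$. It satisfies $\beta(p_1)\neq0$. Any point $p_0\in W(\cc)$ satisfies $\beta(p_0)=0$.

Join the images of $p_0$ and $p_1$ in $\aff^n_F$ by a line. Composing with $W'\to W$ gives an open subset $J\subset\aff^1_F$ containing $0$ and $1$, and a morphism $\rho\colon J\to W$ with $\rho(0)=p_0$ and $\rho(1)=p_1$. The residue field of a closed point of $\aff^1_F$ is a finite extension of $F$, so it is henselian. By Lemma~\ref{lem:local}, applied to the completion at that point, $\rho^*\beta$ has trivial residue there. By~\ref{f:faddeev} and the injectivity of $\Br J\to\Br F(J)$, the class $\rho^*\beta$ is constant. Hence $\beta(p_1)=\beta(p_0)$ in $\Br F$, a contradiction.
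\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

It remains to put the threefolds $X_\eps$ into a family of Fano varieties.

\begin{proposition}\label{prop:fano}
There are a smooth connected curve $T$, an \'etale morphism $\eps\colon T\to\cc\setminus\{0,1,\pm i\}$, and a family $\mathcal X\to T$ of Gorenstein terminal Fano threefolds, such that $\mathcal X_b$ is birational to $X_{\eps(b)}$ for every closed point $b\in T$.
\end{proposition}

\begin{proof}
\emph{Step 1: the base.} Write $h\coloneqq t^2+1$ and $G\coloneqq(1-\eps t)(x-t)$. If
\[
4c_0(c_0-\eps)=1\quad\text{and}\quad4(c_1-\eps)(c_1-1)=(1+\eps)^2,
\]
then there are linear polynomials $\ell_1,\ell_2$ in $t$ with
\[
\ell_1^2=c_0h+t(1-\eps t),\qquad\ell_2^2=c_1h+(t-1)(1-\eps t).
\]
Put $c\coloneqq c_0(1-x)+c_1x$. Evaluating at $x=0$ and $x=1$ proves the identity
\begin{equation}\label{eq:Q}
Q\coloneqq(x-1)\ell_1^2+ch=x\ell_2^2+G.
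\end{equation}
Regard $c_0,c_1,\ell_1,\ell_2$ as algebraic functions of $\eps$, with $c_0=1/2$ and $c_1=(1+\sqrt2)/2$ at $\eps=0$. At $\eps=0$, the roots of $\ell_1$ and $\ell_2$ are $-1$ and $1-\sqrt2$, and the following conditions hold:
\begin{enumerate}[label=(\alph*)]
\item\label{c:distinct} $c_0c_1(c_0-c_1)\neq0$,
\item\label{c:independent} $\ell_1$ and $\ell_2$ are linearly independent, and
\item\label{c:Q1} the coefficient $Q_1=\ell_2^2+1-\eps t$ of $x$ in $Q$ is not the zero polynomial.
\end{enumerate}
Let $T$ be a connected curve, \'etale over $\cc\setminus\{0,1,\pm i\}$, on which these functions are regular and the three conditions hold.

\emph{Step 2: the conic bundle.} Let $\mathbf P$ be the $\pp^2$-bundle over $\pp^1\times\pp^1$ whose Cox coordinates have degrees
\begin{gather*}
\deg x_0=\deg x_1=(1,0,0),\qquad\deg t_0=\deg t_1=(0,1,0),\\
\deg u=(1,0,1),\qquad\deg v=(0,0,1),\qquad\deg w=(1,1,1).
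\end{gather*}
We homogenize the polynomials above using $x=x_1/x_0$ and $t=t_1/t_0$. For a closed point of $T$, let $\widetilde X\subset\mathbf P$ be the hypersurface of degree $(3,2,2)$ given by
\begin{equation}\label{eq:model}
x_0w^2=(x_1-x_0)(\ell_1u+x_1\ell_2v)^2+ch\,\bigl(u^2-x_1(x_1-x_0)v^2\bigr).
\end{equation}
The right side is a binary form in $u,v$ with leading coefficient $Q$. By~\eqref{eq:Q}, its determinant is $-x_1(x_1-x_0)chG$. Hence the generic fiber of $\widetilde X\to\pp^1\times\pp^1$ is the conic with class
\[
\bigl(Q,(x-1)ch\bigr)+(Q,xG)=(x-1,ch)+(x,G)=\alpha_\eps.
\]
The first equality uses~\eqref{eq:symbol} and~\eqref{eq:Q}, and the second uses $(x-1,c)\in\Br\cc(x)=0$.

\emph{Step 3: singularities.} The discriminant curve $\Delta$ of~\eqref{eq:model} consists of the lines $x=0,1,\infty$, the line $c=0$, the lines $t=\pm i,\eps^{-1}$, and the diagonal. It is reduced by~\ref{c:distinct}, and it has only nodes away from the line $c=0$. Along $c=0$, the conic has rank $2$ by~\ref{c:distinct} and~\ref{c:independent}. A fiber of rank $0$ would give a point of multiplicity at least three on $\Delta$, so there is none. Thus $\widetilde X$ is flat over $\pp^1\times\pp^1$, irreducible, and birational to $X_\eps$.

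Near a fiber of rank $2$, the equation is analytically equivalent to $u^2+v^2+dw^2=0$, where $d$ is a local equation of $\Delta$. Since $\Delta$ is reduced, $\widetilde X$ has at most an isolated singularity of type $cA$ there.

A fiber of rank $1$ lies over a node of $\Delta$, with maximal ideal $\mathfrak m$. Near it, the equation becomes $w^2=d_0u^2+2d_1uv+d_2v^2$ with $d_j\in\mathfrak m$. If $\widetilde X$ were singular on this fiber, then after a constant change of $u,v$ we would have $d_0\in\mathfrak m^2$. The curve $d_1^2-d_0d_2=0$ would then not have a node. So $\widetilde X$ is smooth there. We conclude that $\widetilde X$ has only isolated compound Du Val singularities, so it is Gorenstein and terminal \cite[Corollary 5.38]{KM98}.

\emph{Step 4: the anticanonical model.} By adjunction, $-K_{\widetilde X}$ has degree $(4,3,3)-(3,2,2)=(1,1,1)$. The seven monomials $w$, $t_ju$, and $x_lt_jv$ of this degree have no common zero, so they define a morphism $\psi\colon\widetilde X\to\pp^6$.

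We claim that $\psi$ contracts no divisor. It is injective on $\{v\neq0\}$. The locus $\{v=0\}\subset\widetilde X$ is given by $x_0w^2=Qu^2$, where $Q=x_0Q_0+x_1Q_1$. Its intersection with $\{u=0\}$ is a curve. Where $v=0$ and $u\neq0$, the map $\psi$ determines $t$ and $w/u$. These determine $(x_0:x_1)$ unless $Q_1=w^2-Q_0u^2=0$. By~\ref{c:Q1}, this happens for only finitely many pairs $(t,w/u)$. The claim follows.

Hence the Stein factorization $\widetilde X\to X$ of $\psi$ is a small birational morphism. The divisor $-K_X$ is ample and Cartier, and its pullback is $-K_{\widetilde X}$. So $X$ is a Gorenstein terminal Fano threefold. Finally, take the Stein factorization in the family over $T$. After shrinking $T$, it is flat and commutes with passing to fibers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Combine Theorems~\ref{thm:dense} and~\ref{thm:obstruction}.
\end{proof}

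\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the family of Proposition~\ref{prop:fano}. The map $\eps\colon T\to\cc$ is open for the Euclidean topology and has finite fibers. So $T_{\rm st}$ is dense by Theorem~\ref{thm:explicit}(1), and countable by Theorem~\ref{thm:explicit}(2). A constructible subset of $T$ is finite or has finite complement, so $T_{\rm st}$ is not constructible.

For the smooth family, take a projective resolution of $\mathcal X$. After removing finitely many points from $T$, it is smooth over $T$ and its fibers are birational to those of $\mathcal X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:param}]
Assume that finitely many projective morphisms $\mathcal Z_j\to T_j$ parametrize these threefolds. After stratifying the $T_j$, we may assume that they are flat. Their relative dualizing sheaves are then line bundles with relatively ample duals, and the same holds for the family $\mathcal X\to T$ of Proposition~\ref{prop:fano}.

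Isomorphisms preserve the anticanonical polarization. So the scheme of isomorphisms between fibers of $\mathcal X$ and fibers of $\mathcal Z_j$ is of finite type over $T\times T_j$. Its image in $T$ is constructible by Chevalley's theorem. The closed points of the union of these images form $T_{\rm st}$, which contradicts Theorem~\ref{thm:main}.
\end{proof}

\section{Examples and questions}\label{sec:examples}

Throughout this section, $\eps\notin\{0,1,\pm i\}$. We first note that the failure of stable rationality is not confined to transcendental parameters.

\begin{example}
Let $\eps$ be a rational number whose numerator, in lowest terms, has an odd prime factor; for instance, $\eps=3$. By Theorem~\ref{thm:obstruction}, the threefold $X_\eps$ is not retract rational. The same holds for every $\eps\in\mathbb Q(i)$ of positive $3$-adic valuation. So the algebraic parameters for which $X_\eps$ is not stably rational are also dense in $\cc$.
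\end{example}

The next example shows that the factor $\pp^5$ in Theorem~\ref{thm:explicit} cannot be dropped. It is the only place where we use \cite{CKPZ26}.

\begin{example}\label{ex:irrational}
The class $\alpha_\eps$ ramifies along seven curves in $\pp^1\times\pp^1$, with the following residues:
\[
\begin{array}{c|c|c|c|c|c}
x=0&x=1&x=\infty&t=\eps^{-1}&t=\pm i&x=t\\ \hline
t(1-\eps t)&t^2+1&(1-\eps t)(t^2+1)&x&x-1&x
\end{array}
\]
Their union has bidegree $(4,4)$ and $15$ nodes. The double covers defined by the residues ramify at $8$ of the nodes. Let $V$ be the blow-up of the other $7$. The class $\alpha_\eps$ is unramified along the exceptional curves, so its ramification curve $\Delta_V$ on $V$ lies in $|{-2K_V}|$. The double covers now ramify exactly at the nodes of $\Delta_V$. Hence $X_\eps$ is birational to a standard conic bundle over $V$ with discriminant $\Delta_V$ (see \cite[Theorem 5.7]{Sar82} and \cite[Section 3]{HKT23}).

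By \cite[Theorem A]{CKPZ26}, a standard conic bundle over a rational surface with $|2K_V+\Delta_V|\neq\emptyset$ is irrational. So $X_\eps$ is not rational.
\end{example}

The last example shows that the stable rationality of $X_\eps$ does not come from its generic fiber over $\cc(t)$.

\begin{example}\label{ex:generic}
Over $K'\coloneqq K\bigl(\sqrt{t(1-\eps t)(t^2+1)}\bigr)$, formula~\eqref{eq:alpha-c} becomes
\[
\alpha_\eps=\bigl(t^2+1,x(x-1)\bigr)+(t,x-t).
\]
The first summand ramifies exactly at $x=0,1$, and the second exactly at $x=t,\infty$. They agree over $K'(x)(C_{\alpha_\eps})$, so they define a class that is unramified over $K'$. This class is not constant, by~\ref{f:witt}. Hence the generic fiber of $t\colon X_\eps\dashrightarrow\pp^1$ is not stably rational over $K'$, nor over $K$.
\end{example}

The Fano threefolds of Proposition~\ref{prop:fano} are singular. They are not $\mathbb Q$-factorial, since $\psi$ contracts the curve $u=v=0$. The following question includes the expectation for cubic threefolds stated in \cite[Section 5]{TZ26}.

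\begin{question}
Is there a family of smooth Fano threefolds for which $T_{\rm st}$ is not constructible?
\end{question}

Our proof gives a sufficient condition for stable rationality in terms of Hodge classes on $\Sigma_\nu$. We do not know whether it is necessary.

\begin{question}
For which algebraic numbers $\eps$ is $X_\eps$ stably rational?
\end{question}

Finally, Example~\ref{ex:irrational} shows that our family gives no information on the following problem.

\begin{question}
Is rationality a constructible condition in families of complex threefolds?
\end{question}

\end{document}
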